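\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\Lie}{\mathcal L}
\newcommand{\bS}{\mathbf S}
\newcommand{\bX}{\mathbf X}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fD}{\mathfrak D}
\newcommand{\gl}{g_{\rm lin}}
\newcommand{\tc}{\tilde\chi}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Price's law for linearized gravity on stationary space-times beyond Kerr}
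\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Price's law from local energy decay for the linearized Einstein and Einstein--Maxwell equations. The background is stationary, axisymmetric about its spin, and arbitrary inside a compact set. Assuming weak local energy decay modulo zero modes and a zero resolvent bound modulo gauge, we show that the entire perturbation decays locally, modulo gauge, like $t^{-7}$ in vacuum and like $t^{-5}$ in the Einstein--Maxwell case. We compute the leading term and show that both rates are attained. The result is unconditional for weakly charged, slowly rotating Kerr--Newman black holes and for subextremal Kerr black holes.
\end{abstract}

\maketitle

\section{Introduction}

When an isolated gravitating body is perturbed, the long range field of its mass scatters part of the outgoing radiation back and leaves a tail. Price \cite{Pr} predicted that on the Schwarzschild space-time a field of spin $s$ with compactly supported data has a tail of size $t^{-2s-3}$. Our aim is to prove this law for the linearized Einstein and Einstein--Maxwell equations themselves, that is, for the whole perturbation of the metric and of the potential, on backgrounds with no special algebraic structure.

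For scalar waves, Tataru \cite{Ta} showed that the rate $t^{-3}$ follows from local energy decay and the form of the metric near infinity. Metcalfe, Tataru and Tohaneanu \cite{MTT1} extended this to nonstationary metrics. See \cite{DSS} for a spectral approach on Schwarzschild, \cite{AAG,H1} for the leading term, and \cite{LO} for a general theory on dynamical backgrounds.

Our starting point is the spin 1 result of Metcalfe, Tataru and Tohaneanu \cite{MTT2}. They obtained the rate $t^{-4}$ for test Maxwell fields from local energy decay and a zero resolvent bound, and accounted for the two zero modes by the electric and magnetic charges. They asked whether this approach extends to spin 2, and in particular whether the additional zero modes can be tracked when the background is not Kerr.

The sharp results for spin 2 that we know of rely on decoupled equations. The tails of the two extreme curvature components on Kerr were found by Ma and Zhang \cite{MZ} and by Millet \cite{Mi} from the Teukolsky equation. For the full system, linear stability is known for Schwarzschild \cite{DHR}, Reissner--Nordstr\"om \cite{G}, Kerr \cite{ABBM,HHV1,AHW,HHV2}, and weakly charged, slowly rotating Kerr--Newman \cite{He}. The rate obtained in \cite{HHV2,He} is $t^{-2+\epsilon}$ modulo gauge. For the nonlinear stability of Kerr see \cite{H2,Sz}. Formal computations \cite{BD,Po,RP} suggest that the tail should be insensitive to the nature of the central body.

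We answer the question of \cite{MTT2} affirmatively for stationary backgrounds which are invariant under the rotations fixing their angular momentum. Apart from this symmetry the multipole moments are unrestricted, and the equations in a compact set are left unspecified. Under the analogues of the two hypotheses of \cite{MTT2}, a localized perturbation satisfies, on compact sets,
\[
U=\text{pure gauge}+t^{-2s-3}\,\Psi+O(t^{-2s-3-\delta}).
\]
Here $s=2$ in vacuum and $s=1$ for the Einstein--Maxwell system. The profile $\Psi$ is the stationary response of the body to a uniform tidal or electromagnetic field, whose strength is given by a universal formula.

The hypotheses can be checked using \cite{He,HHV2}. In particular we obtain Price's law for the coupled gravitational and electromagnetic perturbations of weakly charged, slowly rotating Kerr--Newman black holes. To our knowledge no sharp decay result was available for this system. Its separability was discovered only recently \cite{H3}, and is not used here.

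As in \cite{MTT1,MTT2}, we alternate between the Minkowski equation at distance $r\approx t$ and the zero resolvent bound at $r\ll t$. There are three main differences. First, the zero modes make solutions grow, and a direct commutation with the scaling field loses further powers of $t$ each time. A resolvent argument shows that a single power suffices. Second, near the light cone we estimate fields only as distributions at scale $t$. In this topology the conservation of the source shows at once that there is no radiation below multipole order $s$. Third, the zero modes are of two kinds. Those detected by symmetries of the background have conserved charges, as for Maxwell fields. The others describe the position, velocity and orientation of the body. They are pure gauge near the body, but would produce slower tails if present. They enter our iteration as constants of integration, and we eliminate them with the ten Poincar\'e charges.

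Unlike \cite{MTT2}, we do not allow time dependent backgrounds, and we do not prove peeling estimates. For backgrounds other than the two families above the theorem is conditional.

\section{Notation and setup}

\subsection{Notations}
We write $z=(t,x)$, $r=|x|$, $m$ for the Minkowski metric and $\Box=-\partial_t^2+\Delta$. Tensors are taken in Cartesian components. A field is \emph{forward} if it vanishes for $t\ll0$. The forward inverse of $\Box$ is
\[
\Box^{-1}f=-\tfrac1{4\pi}E*f,\qquad E=r^{-1}\delta(t-r).
\]
The Fr\'echet space $\cS^a$ consists of the time independent functions with $|\partial^\alpha u|\lesssim\la r\ra^{a-|\alpha|}$. We set $\bS^a=\cS^a\times\cS^{a-1}$, and denote by $\fD$ the class of operators $\cS^{-1}\partial^2+\cS^{-2}\partial+\cS^{-3}$.

A field $v$ of spin 2 is a symmetric 2-tensor. In this case $\bar v=v-\frac12m\operatorname{tr}v$, $D\zeta=\Lie_\zeta m$, and $\cR v$ is the Riemann tensor linearized at $m$. A field of spin 1 is a 1-form, and then $\bar v=v$, $D\zeta=d\zeta$, $\cR v=dv$. We call $\cR v$ the field strength. For either spin the flat field operator is
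\begin{equation}\label{flat}
P_sv=\overline{\Box v-D\dv\bar v},
\end{equation}
and $P_sD=0$, $\cR D=0$, $\dv P_s=0$, $\dv\overline{D\zeta}=\Box\zeta$. For vector fields we often use
\begin{equation}\label{korn}
\partial_\alpha\partial_\beta\zeta_\mu=\Gamma_{\mu\alpha\beta}[D\zeta],\qquad
\Gamma_{\mu\alpha\beta}[v]=\tfrac12(\partial_\alpha v_{\beta\mu}+\partial_\beta v_{\alpha\mu}-\partial_\mu v_{\alpha\beta}).
\end{equation}

\subsection{Space-times}
We work on $\R\times\R^3$ or on $\R\times(\R^3\setminus B(0,r_0))$. In the exterior region $r\ge R_0$ we assume:

\smallskip
$(i)$ $(g,F)$ is a time independent solution of the Einstein--Maxwell equations.

$(ii)$ For some $M\ne0$, $J\in\R^3$, $e\in\R$ and a rotation invariant $g_{\rm rad}\in\cS^{-2}$,
\begin{gather*}
g=m+\gl+g_{\rm rad}+\cS^{-3},\qquad F=e\,r^{-2}dr\wedge dt+\cS^{-3},\\
\gl=\frac{2M}r(dt^2+dx^2)-\frac4{r^3}(J\times x)\cdot dx\,dt.
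\end{gather*}

This is the usual form of a stationary end in its rest frame \cite{BS}. As distributions, $P_2\gl=-16\pi\mathsf T$, where $\mathsf T$ is the stress-energy tensor of a point particle at rest at the origin, with mass $M$ and spin $J$.

\subsection{The linearized system}
We treat two problems together. In the \emph{Einstein--Maxwell case} we put $s=1$, and the unknown is the perturbation $U=(h,A)$ of the metric and the potential. In the \emph{vacuum case} we put $s=2$ and $F=0$, and everything referring to $A$ or to $\lambda$ below is to be omitted.

In the exterior, let $\cP$ be the linearization of the Euler--Lagrange operator, and let
\[
\cD\eta=(\Lie_\xi g,\ \iota_\xi F+d\lambda),\qquad\eta=(\xi,\lambda).
\]
Then $\cP\cD=0$ and $\cD^*\cP=0$, with the natural pairing $\la\cdot,\cdot\ra$ between sources and fields. After multiplying the two equations by constants,
\begin{equation}\label{Pstructure}
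\cP-P_2\oplus P_1\in\fD.
\end{equation}
The diagonal block of spin $s$ is $P_s+Q_1+r^{-1}\fD$. Here $Q_1$ is the first variation of this block at $m$ in the direction $\frac{2M}r(dt^2+dx^2)$. Its coefficients are linear combinations of the functions $\partial^\alpha(1/r)$, $|\alpha|\le2$.

The region $r<R_0$ is a black box. There the fields may have further components, defined on compact subdomains, and $\cP$ may contain further equations. Such components are always estimated like $h$.

\smallskip
$(iii)$ $\cP$ and $\cD$ extend to differential operators with smooth time independent coefficients, $\cD=\cD_0+\cD_1\partial_t$ has first order, and $\cP\cD=0$. We have $\cD(0,1)=0$. If $K$ is $\partial_t$ or a rotation fixing $J$, then $\cD(K,\lambda_K)=0$ for some $\lambda_K\in\cS^{-1}$.

\smallskip
Thus the background is axisymmetric about $J$, and spherically symmetric if $J=0$. We denote by $\fk$ the span of $(0,1)$ and of the pairs $(K,\lambda_K)$. We write $\cD\xi$ for $\cD(\xi,0)$, and $U\simeq U'$ if $U-U'=\cD\eta$ with $\eta$ smooth and forward.

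We also need a gauge fixed form of the equations.

\smallskip
$(iv)$ $L$ is a time independent differential operator, equal to $g^{\alpha\beta}\partial_\alpha\partial_\beta+\cS^{-2}\partial+\cS^{-3}$ in the exterior. For smooth forward $f$ the problem $LU=f$ has a unique smooth forward solution, which depends causally on $f$.

\smallskip
A \emph{localized perturbation} is a smooth forward field $U$ such that $\cP U$ and $LU$ have compact support. One obtains such a field by cutting off in time a gauge fixed solution with compactly supported data. Only for the lower bound do we use that the gauge condition propagates:

\smallskip
$(v)$ Every $f\in C_c^\infty(\{r>R_0\})$ with $\cD^*f=0$ equals $\cP U$ for a localized perturbation $U$.

\subsection{Charges}\label{ss:charges}
We use the charges of Abbott and Deser \cite{AD} in the following form. If $\cD\kappa=0$, then $\cD(\phi(t)\kappa)=\phi'\cD_1\kappa$. Suppose that $\cD^*f=0$ and that, on bounded time intervals, $f$ has compact support in $r>R_0$. It follows that
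\[
q_\kappa(f)=\int\la f,\cD_1\kappa\ra\,dx
\]
is independent of $t$. Hence it vanishes if $f$ is forward. By cutting off in time, it also vanishes if $f=\cP V$ and $V$ has the same support property.

Fix a cutoff $\chi_0(r)$ supported in $r>R_0$ and equal to 1 for large $r$, and define
\[
\cQ U(t)=\big(q_\kappa([\cP,\chi_0]U)\big)_{\kappa\in\fk}.
\]
On solutions this is independent of $\chi_0$, and $\cQ\cD=0$. Taking $f=\cP(\chi_0U)$ shows that $\cQ U=0$ for large $t$ if $U$ is a localized perturbation.

In the flat case, let $\Theta$ be a Poincar\'e vector field. Then $\int_{r\le\rho}(P_2v)^{0\mu}\Theta_\mu\,dx$ equals the integral $\mathfrak q_\Theta(v;\rho)$ over $r=\rho$ of an expression $\Theta\,\partial v+\partial\Theta\,v$. It vanishes for $v=D\zeta$. If $\Xi$ is another Poincar\'e field, the numbers $\mathfrak q_\Theta(\Lie_\Xi\gl;\rho)$ are, up to constants, the variations under $\Xi$ of the momentum, angular momentum and center of mass of $\mathsf T$. Since $M\neq0$, we have:

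\smallskip
$(*)$ If $\mathfrak q_\Theta(\Lie_\Xi\gl)=0$ for all translations $\Theta$, then $\Xi$ has no boost part. If this holds for all $\Theta$, then $\Xi$ is a \emph{symmetry}, that is, a time translation plus a rotation fixing $J$.

\subsection{Local energy decay and the zero resolvent bound}

\begin{definition}\label{d:led}
$L$ has \emph{weak local energy decay modulo zero modes} if there are continuous operators $\Pi_1,\dots,\Pi_N:C_c^\infty\to C^\infty$, acting in $x$, with the following property. For all $R$, $n$ and $\epsilon>0$ there is $n'$ such that
\begin{equation}\label{led}
\Big\|L^{-1}f-\sum_{j=1}^N\Pi_j\partial_t^{-j}f\Big\|_{H^n([0,T]\times\{r\le R\})}\lesssim T^\epsilon\|f\|_{H^{n'}},\qquad T\ge1,
\end{equation}
for all smooth $f$ supported in $\{t\ge0,\ r\le R\}$. Here $\partial_t^{-1}$ is the forward primitive.
\end{definition}

Let $\mathsf R(\omega)$ be the Fourier--Laplace transform of $L^{-1}$, for $0<y=\operatorname{Im}\omega<1$. Splitting $f$ into time intervals of length $1/y$ and using Plancherel's theorem, we see that \eqref{led} is equivalent to
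\begin{equation}\label{resolvent}
\mathsf R(\omega)=\sum_{j=1}^N(-i\omega)^{-j}\Pi_j+O(y^{-\epsilon})\quad\text{for all }\epsilon>0.
\end{equation}
All resolvent bounds in this paper are local in $x$. They allow a loss of derivatives and polynomial growth as $|\omega|\to\infty$.

From now on we fix $\sigma\in(\frac12,1)$.

\begin{definition}\label{d:zero}
The \emph{zero resolvent bound modulo gauge} holds if there is a continuous linear map $\Lambda:\bS^{1+\sigma}\to\bS^{2+\sigma}\times\fk$, $\Lambda U=(\eta,\kappa)$, such that the field
\[
\cN U=U-\cD(\eta+t\kappa)=U-\cD_0\eta-\cD_1\kappa
\]
satisfies
\begin{equation}\label{zero}
\|\cN U\|_{\bS^{1+\sigma}}\lesssim\|\cP U\|_{\bS^{\sigma-1}}+|\cQ U|,\qquad U\in\bS^{1+\sigma}.
\end{equation}
That is, each seminorm on the left is controlled by some seminorm on the right.
\end{definition}

This is a quantitative no-hair property. It says that a stationary perturbation whose field strengths decay at infinity, and whose conserved charges vanish, is pure gauge.

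\section{The main result}

We first recall the result for test fields, restricted to compactly supported data.

\begin{theorem}[\cite{MTT2}]
On an asymptotically flat background where the Maxwell system has weak local energy decay and satisfies a zero resolvent bound, its solutions are $O(\la t\ra^{-1}\la t-r\ra^{-3})$ in normalized coordinates.
\end{theorem}

A polynomial $p(\ell)$ in a covector $\ell$, with values in the tensors of spin $s$, is called \emph{admissible} if the contraction of $\bar p(\ell)$ with $\ell$ vanishes identically. When $p$ is admissible and homogeneous of degree $s$, the field $p(\partial)E$ is a burst of quadrupole ($s=2$) or dipole ($s=1$) radiation. Writing $\cR=\cR(\partial)$, we set
\begin{equation}\label{W}
W(p)=-\frac{(2s+2)!\,M}{\pi}\int_{\mathbb S^2}\cR(\ell)p(\ell)\,dn,\qquad\ell=(1,-n).
\end{equation}
This is an algebraic Weyl tensor if $s=2$, and a 2-form if $s=1$.

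\begin{theorem}\label{main}
Assume $(i)$--$(iv)$, \eqref{led} and \eqref{zero}, and let $0<\delta<2\sigma-1$. For every localized perturbation $U$ there is $\tilde U=(h,A)\simeq U$ with the following properties.

(a) For $r\le t/4$ and $t$ large,
\[
|(t\partial_t)^j(\la r\ra\partial_x)^\alpha h|\lesssim\frac{\la r\ra^2}{t^{2s+3}},\qquad
|(t\partial_t)^j(\la r\ra\partial_x)^\alpha A|\lesssim\frac{\la r\ra}{t^{2s+3}}.
\]

(b) On compact spatial sets, and with all derivatives $t\partial_t$, $\partial_x$,
\[
\tilde U=t^{-2s-3}\Psi+O(t^{-2s-3-\delta}),
\]
where $\Psi$ is time independent, $\cP\Psi=0$ and $\cQ\Psi=0$.

(c) There is an admissible homogeneous $p$ of degree $s$ such that $T^{s+2}\tilde U(Tz)\to p(\partial)E$ as $T\to\infty$, as distributions on $\{t,r>0\}$. The field strength of the spin $s$ component of $\Psi$ tends to $W(p)$ as $r\to\infty$.

(d) If $W(p)\ne0$, then no field $U'\simeq U$ is $o(t^{-2s-3})$ in $C^\infty_{\rm loc}$. If $(v)$ holds, then every algebraic Weyl tensor ($s=2$), respectively every 2-form ($s=1$), occurs as $W(p)$ for some localized perturbation.
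\end{theorem}

For a mass quadrupole $I_{ij}\delta(t)$, formula \eqref{W} gives the tidal field $W_{0i0j}=1152\,MI_{ij}$. This agrees with the tail term in the post-Newtonian radiation reaction of Blanchet and Damour \cite{BD}. For an electric dipole $d\,\delta(t)$ it gives the electric field $64\,Md$. The black box affects $p$ and the shape of $\Psi$, but neither the exponent nor the constant in \eqref{W}.

The proof occupies Sections 4--8. Section 4 gives polynomial bounds for all vector field derivatives. Section 5 studies the Minkowski problem at large scales and computes the tail. Section 6 contains the gauge corrections which improve decay, and Section 7 eliminates the motion of the body. These are combined in Section 8.

\subsection{The case of Kerr--Newman and Kerr metrics}

\begin{corollary}
The conclusions of Theorem \ref{main} hold with any $\delta<1$, up to and across the event horizon, for all smooth solutions with compactly supported Cauchy data of:
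\begin{itemize}
\item the linearized Einstein--Maxwell equations on Kerr--Newman with $|a|+|e|\ll M$, where the rate is $t^{-5}$;
\item the linearized Einstein vacuum equations on Kerr with $|a|<M$, where the rate is $t^{-7}$.
\end{itemize}
\end{corollary}

\begin{proof}
We check the hypotheses for every $\sigma$.

\smallskip
1. \emph{The setting.} We place the inner boundary inside the black hole. For large radii we use Boyer--Lindquist time and the coordinates $x_1+ix_2=\sqrt{\varrho^2+a^2}\sin\theta\,e^{i\phi}$, $x_3=\varrho\cos\theta$, where $\varrho=r_{BL}-M$. Then $(i)$--$(iii)$ hold, and $\ker\cD=\fk$.

Let $\Upsilon U=0$ be the linearized wave map and Lorenz gauge of \cite{He}, respectively \cite{HHV2}, and let $L$ be the gauge fixed operator used there. The modifications of the standard gauge in those papers are of lower order, and $L$ satisfies $(iv)$. If a source is conserved, then the gauge fixed forward solution has $\Upsilon U=0$, since $\Upsilon U$ solves a homogeneous wave equation. This gives $(v)$. Any solution with compactly supported data is put in this gauge by solving the wave equation $\Upsilon\cD\eta=\Upsilon U$ with zero data. A time cutoff then makes it a localized perturbation.

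\smallskip
2. \emph{The results we quote.} For Kerr--Newman, He proves that $\mathsf R(\omega)$ exists for $\operatorname{Im}\omega\ge0$, $\omega\neq0$, with polynomial high energy bounds. Near zero it equals $\omega^{-2}B_2+\omega^{-1}B_1+O(|\omega|^{\alpha-1})$ for any $\alpha<1$, with fixed operators $B_j$; see the summary in \cite[\S1.3]{He}. This is \eqref{resolvent}. For Kerr, solutions of $LU=0$ with compactly supported data are locally affine in $t$ up to $O(t^{-1+\epsilon})$ \cite[Theorem 3.2 and \S8]{HHV2}. Duhamel's formula then gives \eqref{led}. Both results hold at every large order of regularity.

At zero frequency the following is proved in \cite[\S\S1.3, 10]{He} and \cite[\S\S5--6]{HHV2}, using the framework of \cite{V}. On weighted Sobolev spaces of fields decaying at a rate between $r^0$ and $r^{-1}$, the operator $\Upsilon\cD$ is invertible and $L$ is Fredholm. The kernel of $L$ consists of linearized Kerr(--Newman) solutions plus pure gauge fields.

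Recall that $\Delta:\cS^c\to\cS^{c-2}$ is onto for noninteger $c>-1$, and that its kernel consists of polynomials. Both of our operators are $\Delta+\fD$ near infinity. Solving with $\Delta$ finitely many times therefore reduces growing sources to decaying ones, and shows that solutions with decaying sources decay modulo a finite dimensional space. Hence $\Upsilon\cD:\bS^{2+\sigma}\to\bS^\sigma$ and $L:\bS^{1+\sigma}\to\bS^{\sigma-1}$ are Fredholm.

\smallskip
3. \emph{No hair.} Let $U\in\bS^{1+\sigma}$ satisfy $\cP U=0$ and $\cQ U=0$. We claim that $U=\cD(\eta+t\kappa)$ with $\eta\in\bS^{2+\sigma}$ and $\kappa\in\fk$. By \eqref{flat}, for noninteger $c>0$,
\begin{equation}\label{static}
v\in\cS^c,\ P_sv\in\cS^{c-3}\ \Longrightarrow\ v=D\zeta+\text{polynomial}+\cS^{c-1},\quad\zeta\in\cS^{c+1}.
\end{equation}
Apply this to $\chi_0h$ with $c=1+\sigma$. After subtracting $\cD\zeta$, with a quadratic polynomial added to $\zeta$, we have
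\[
h=h_1+\cS^\sigma,\qquad h_1=(\mathbf a\cdot x)\,dt^2+2(\mathbf b\times x)\cdot dx\,dt.
\]
Let $\psi_\rho$ be a cutoff to $r\gtrsim\rho$, and let $\Xi$ be a spatial translation or rotation. Since $\cD^*\cP=0$, we have $\int\la\cP(\psi_\rho U),\cD\Xi\ra\,dx=0$. Also $\cD\Xi\in\cS^{-2}$. So, up to $O(\rho^{\sigma-1})$, this integral is a nonzero multiple of
\[
\int\la P_2(\psi_\rho h_1),\Lie_\Xi\gl\ra\,dx=16\pi\int\la h_1,\Lie_\Xi\mathsf T\ra\,dx.
\]
Translations give $M\mathbf a=0$ and rotations give $\mathbf b\times J=0$. Thus $h_1$ is removed by a term $\cD(t\kappa)$.

Next apply \eqref{static} with $c=\sigma$, first to $h$ and then to $A$. The constants which appear are removed by linear gauge parameters and by terms $\cD(t\kappa)$. Now both components of $U$ are in $\cS^{\sigma-1}$. We arrange $\Upsilon U=0$, keeping this decay, by solving once with $\Delta$ and then inverting $\Upsilon\cD$. By Step 2, $U$ is a linearized Kerr(--Newman) solution plus gauge.

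Evaluating $\cQ U=0$ at infinity gives $\dot M=\dot e=0$ and $\dot J\perp J$, with $\dot J=0$ if $J=0$. What remains is a rotation of the black hole, so the original field is $\cD\eta'$ for some $\eta'$. As it is time independent, $\partial_t\eta'\in\fk$, and $\eta'=\eta+t\kappa$. Integrating the covariant form of \eqref{korn} along rays shows that $\eta\in\bS^{2+\sigma}$.

\smallskip
4. \emph{The estimate.} Fredholm maps between Fr\'echet spaces have continuous inverses modulo finite rank. Using these for $\Upsilon\cD$ and then for $L$, we write
\[
U=\cD\Lambda'U+G\cP U+\Pi U,\qquad U\in\bS^{1+\sigma},
\]
with continuous operators, $\Pi$ having finite rank. This identity shows that $(\cP,\cQ)\Pi U$ is controlled by the right side of \eqref{zero}. Split the range of $\Pi$ into the kernel of $(\cP,\cQ)$ and a complement. The first part of $\Pi U$ is pure gauge by Step 3. The second is controlled by $(\cP,\cQ)\Pi U$, by finite dimensionality. This proves \eqref{zero}.
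\end{proof}

\section{Vector field estimates}

Let $Z$ stand for the translations, the rotations $\Omega$ and the scaling field $S=t\partial_t+x\cdot\partial_x$. Let $\mathcal A$ be the space of smooth functions supported in $\{t\ge1,\ r\le2t\}$ such that $|Z^\alpha u|\le C_\alpha t^{N}$ for all $\alpha$, with $N$ independent of $\alpha$. It is preserved by $\Box^{-1}$.

\begin{definition}
A function $u\in\mathcal A$ belongs to $X^{b,\gamma}$ if for every $\epsilon>0$ the following two bounds hold. In each cone $r\le\theta t$ with $\theta<1$,
\begin{equation}\label{Xa}
|(t\partial_t)^j(\la r\ra\partial_x)^\alpha u|\lesssim t^{-b+\epsilon}(\la r\ra/t)^\gamma\quad\text{for all }j,\alpha.
\end{equation}
For some $n$ and all $\phi$ supported in $\{\frac12\le t\le2,\ r\ge\frac18\}$,
\begin{equation}\label{Xb}
\Big|\int u(Tz)\phi(z)\,dz\Big|\lesssim T^{-b+\epsilon}\|\phi\|_{C^n},\qquad T\ge1.
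\end{equation}
We set $X^{b,\infty}=\bigcap_\gamma X^{b,\gamma}$ and $\bX^{b,\gamma}=X^{b,\gamma}\times X^{b+1,\gamma-1}$.
\end{definition}

These spaces decrease in both indices. We use without comment the rules
\begin{gather*}
\partial:X^{b,\gamma}\to X^{b+1,\gamma-1},\qquad\cS^{-c}X^{b,\gamma}\subset X^{b+c,\gamma-c},\qquad\fD:X^{b,\gamma}\to X^{b+3,\gamma-3},\\
X^{b+c,\gamma-c}\subset X^{b,\gamma}\quad(c\ge0).
\end{gather*}
For a function of $t$ with values in a Fr\'echet space, $w=O_*(t^{-c})$ means that $(t\partial_t)^jw=O(t^{-c+\epsilon})$ for all $j$ and all $\epsilon>0$.

\begin{lemma}\label{l:ell}
Let $\theta<\theta'<1$ and let $R$ be large. Suppose that $u$ is annihilated by an operator in $\Box+\fD$ for $R\le r\le\theta't$, and that $|S^ju|\lesssim t^N$ there for all $j$. Then $|(t\partial_t)^j(r\partial_x)^\alpha u|\lesssim t^N$ for $2R\le r\le\theta t$. If $\Box u=0$ and the bounds hold in all of $r\le\theta't$, then $|(t\partial)^\alpha u|\lesssim t^N$ for $r\le\theta t$. Both statements are local in $\log t$.
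\end{lemma}

\begin{proof}
In the coordinates $(\log t,x/t)$, the field $S$ is the first coordinate derivative. As $S$ is timelike, the terms of the equation without $S$ form an elliptic operator in $x/t$. After rescaling each dyadic region of $|x|/t$ to unit size, it is uniformly elliptic with uniformly smooth coefficients. The other terms contain at most one derivative in $x/t$. Interior elliptic regularity bounds $S^ju$ in $H^k$, by induction on $k$ and, for each $k$, on $j$. For $\Box$ no dyadic rescaling is needed.
\end{proof}

\begin{proposition}\label{p:start}
Assume \eqref{led}. After a time translation, every localized perturbation belongs to $\bX^{b,1+\sigma}$ for some $b\in\R$.
\end{proposition}

\begin{proof}
\emph{The exterior model.} Let $\tilde L=\Box+\psi_R(L-\Box)$, with $\psi_R$ a cutoff to $r\gtrsim R$. We use the norms
\[
\|u\|_{LE^1}=\sup_j2^{-j/2}\|(\partial u,\la r\ra^{-1}u)\|_{L^2(\la r\ra\approx2^j)},\qquad
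\|f\|_{LE^*}=\sum_j2^{j/2}\|f\|_{L^2(\la r\ra\approx2^j)}.
\]
For $R$ large, $\tilde L$ is a small asymptotically flat perturbation of $\Box$. By \cite{MT},
\[
\|u\|_{LE^1[0,T]}\lesssim\|\partial u(0)\|_{L^2}+\|\tilde Lu\|_{LE^*[0,T]}.
\]
The matrix valued lower order terms are absorbed here, as they map $LE^1$ to $LE^*$ with norm $O(R^{-1})$. Translation derivatives are added in the same way.

The commutators $[\tilde L,\Omega]$ and $[\tilde L,S]-2\tilde L$ lie in $\fD$. On functions supported in $r\lesssim T$, operators in $\fD$ map $LE^1$, with one more translation derivative, to $LE^*$ with norm $O(\log T)$. By induction on the number of fields $\Omega$ and $S$, the estimate holds for all $Z^\alpha u$, with a loss of powers of $\log T$.

\smallskip
\emph{The resolvent.} Say that a holomorphic family $\mathsf B(\omega)$ has \emph{order} $N$ if
\[
\partial_\omega^j\mathsf B=O\big(y^{-\epsilon}\min(1,|\omega|)^{-N-j}\big)\quad\text{for all }j\ge0,\ \epsilon>0.
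\]
If $\mathsf B$ has some order and is $O(y^{-\epsilon})$ for all $\epsilon$, then it has order 0. This follows by interpolation on horizontal segments of length $|\omega|/2$, since $|\omega|\ge y$.

By the vector field bounds above, solutions of $\tilde Lu=0$ with compactly supported data satisfy $t^j\partial_t^{j+1}u\in L^1_t$, locally in $x$. So the resolvent $\tilde{\mathsf R}$ of $\tilde L$ has order 1. It is bounded by the local energy estimate, and therefore has order 0.

We claim that $\mathsf R$ has order $N$. Take cutoffs $\chi_1,\chi_2$ equal to 1 near infinity and supported where $\tilde L=L$, with $\chi_1\chi_2=\chi_1$. On fields supported in a fixed large ball, define
\begin{align*}
\mathsf E(\omega)(v_1,v_2)&=v_1+\chi_2\tilde{\mathsf R}v_2,\\
\mathsf K(\omega)(v_1,v_2)&=L(\omega)v_1+\chi_2v_2+[L(\omega),\chi_2]\tilde{\mathsf R}v_2,\\
\mathsf J(\omega)f&=\big((1-\chi_1)\mathsf Rf,\ \chi_1f+[L(\omega),\chi_1]\mathsf Rf\big).
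\end{align*}
Thus $\mathsf K=L(\omega)\mathsf E$, and $\mathsf K$ and $\mathsf J$ preserve the support condition. Uniqueness of forward solutions gives
\[
\mathsf R\mathsf K=\mathsf E,\qquad\mathsf E\mathsf J=\mathsf R,\qquad\mathsf K\mathsf J=I.
\]
Both $\mathsf E$ and $\mathsf K$ have order 0. By \eqref{resolvent}, $\mathsf J=\mathsf J_0+\mathsf J_1$, where $\mathsf J_0$ is a Laurent polynomial of order $N$ and $\mathsf J_1=O(y^{-\epsilon})$. The family $\mathsf K\mathsf J_0=I-\mathsf K\mathsf J_1$ has order $N$ and is $O(y^{-\epsilon})$. Hence it has order 0.

Now fix $\omega_0$ and put $\mathsf A(\omega)=\mathsf J_0(\omega)+\mathsf J_1(\omega_0)$. At $\omega=\omega_0$ we have $\mathsf K\mathsf A=I$. At this point the derivatives of $\mathsf K\mathsf A$ satisfy the bounds of order 0, and those of $\mathsf E\mathsf A$ the bounds of order $N$, uniformly in $\omega_0$. Differentiating $\mathsf R\,\mathsf K\mathsf A=\mathsf E\mathsf A$ at $\omega_0$ gives
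\[
\partial_\omega^j\mathsf R=\partial_\omega^j(\mathsf E\mathsf A)-\sum_{i=1}^j\binom ji\partial_\omega^{j-i}\mathsf R\ \partial_\omega^i(\mathsf K\mathsf A),
\]
and the claim follows by induction on $j$.

\smallskip
\emph{Conclusion.} Since $LU\in C_c^\infty$, inverting the Laplace transform on the line $y=1/t$ gives $t^j\partial_t^{N+j}U=O(t^\epsilon)$ locally. Thus $|Z^\alpha U|\lesssim t^{N+1}$ on compact spatial sets, for all $\alpha$. The model estimate for $\tilde L(\chi_1U)=\chi_1LU+[L,\chi_1]U$, Sobolev embedding and finite speed of propagation show that a time translate of $U$ is in $\mathcal A$. Lemma \ref{l:ell} gives \eqref{Xa} for very negative $b$, and \eqref{Xb} is then trivial.
\end{proof}

\section{The Minkowski problem at large scales}

If $f\in X^{c,\gamma}$ with $\gamma>-3$, then \eqref{Xb} holds without the restriction $r\ge\frac18$. Let $f=\sum f_\nu$ be a smooth dyadic decomposition, with $t\approx\nu$ on the support of $f_\nu$. We define the moments
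\[
\int z^\alpha f=\sum_\nu\int z^\alpha f_\nu\,dz,\qquad|\alpha|<c-4.
\]
The series converges, and integration by parts is valid in the range of convergence. The next lemma is a form of the moment expansion for distributions; compare \cite{EK}.

\begin{lemma}\label{l:box}
Let $-1<\gamma\le0$ and $f\in X^{b+2,\gamma-2}$. If the moments of $f$ of order less than $b-2$ vanish, then $u=\Box^{-1}f\in X^{b,\gamma}$.
\end{lemma}

\begin{proof}
Let $\phi$ be supported in $\frac12\le t\le2$, and let $\psi$ be the backward solution of $\Box\psi=\phi$. Let $d$ be the least nonnegative integer with $d\ge b-2$, and let $\psi_d$ be the Taylor polynomial of $\psi$ at 0 of degree less than $d$. The moment condition gives
\[
\int u(Tz)\phi(z)\,dz=T^{-2}\sum_\nu\int f_\nu(z)\,(\psi-\psi_d)(z/T)\,dz.
\]
The terms with $\nu\lesssim T$ are $O(T^{-2}\nu^{2-b+\epsilon}(\nu/T)^d)$. For $\nu\gg T$ only $\psi_d$ contributes, and the terms are $O(T^{-2}\nu^{2-b+\epsilon}(\nu/T)^{d-1})$, or zero if $d=0$. Both sums are $O(T^{-b+\epsilon})$. This proves \eqref{Xb}, with no restriction on $r$.

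For \eqref{Xa}, fix $\theta<\theta'<1$. Let $\chi_T$ be a cutoff at scale $T$, supported strictly inside the cone $r<t$ and equal to 1 on $\{t\approx T,\ r\le\theta't\}$. For $u_1=\Box^{-1}(\chi_Tf)$, Kirchhoff's formula gives
\[
|(T\partial_t)^ju_1|\lesssim\int_{|x'|\lesssim T}\frac{T^{-b-2+\epsilon}(\la x'\ra/T)^{\gamma-2}}{|x-x'|}\,dx'\lesssim T^{-b+2\epsilon}(\la r\ra/T)^\gamma.
\]
The spatial derivatives are estimated from $\Delta u_1=\chi_Tf+\partial_t^2u_1$.

The difference $u_2=u-u_1$ is a free wave where $\chi_T=1$. Since $u\in\mathcal A$, Lemma \ref{l:ell} bounds all derivatives of $u_2(Tz)$ by one fixed power of $T$. Also $u_2(Tz)$ is $O(T^{-b+2\epsilon})$ in a negative Sobolev norm. By interpolation all its derivatives are $O(T^{-b+3\epsilon})$.
\end{proof}

Fix $\varphi\in C_c^\infty(\{t>1,\ r<t\})$ with integral 1 and vanishing moments of orders $1,2,3$, and put $E_\varphi=E*\varphi$. If $b\le6$, subtracting a suitable $\pi(\partial)\varphi$ from $f$ enforces the moment condition. So, without that condition, Lemma \ref{l:box} holds up to a term $p(\partial)E_\varphi$. Such a term vanishes for $t-r\gg1$, and lies in $X^{d+2,\infty}$ if $p$ is homogeneous of degree $d$.

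When $p$ is admissible we call $C=p(\partial)E_\varphi$ a \emph{pulse}. By \eqref{flat}, $P_sC$ has compact support. We regard $C$ as a perturbation of the background by multiplying it by $\chi_0$, which changes it only on a compact set.

\begin{lemma}\label{l:gauge}
Let $v\in X^{c,0}$ have spin $s$, and let $P_sv\in X^{c'+2,\gamma-2}$, where $c\le c'<6$ and $\gamma\in(-1,0]\cup\{1\}$. Then
\[
v=D\zeta+C+k,\qquad\zeta\in X^{c-1,0},\quad k\in X^{c',\min(\gamma,0)}.
\]
Here $C$ is a pulse whose polynomial contains only degrees $d\ge s$ with $c\le d+2<c'$. If $\gamma=1$, then also $\partial k\in X^{c'+1,0}$. Finally, $k=\Box^{-1}\overline{P_sv}$ for $t-r\gg1$.
\end{lemma}

\begin{proof}
Subtracting a $C_c^\infty$ field, which we later add to $k$, we may assume that the moments of $v$ of order less than $c-4$ vanish. Then those of $\dv\bar v$ vanish below order $c-3$, and those of $P_sv$ below order $c-2$. By Lemma \ref{l:box}, $\zeta=\Box^{-1}\dv\bar v\in X^{c-1,0}$. By \eqref{flat}, $v-D\zeta=\Box^{-1}\overline{P_sv}$. Set
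\[
\pi(\ell)=\sum_{|\alpha|<c'-2}\frac{(-\ell)^\alpha}{\alpha!}\int z^\alpha P_sv,\qquad C=\Box^{-1}\overline{\pi(\partial)\varphi}.
\]
Since $\dv P_sv=0$, the contraction of $\pi(\ell)$ with $\ell$ vanishes, so $C$ is a pulse. The constant term of such a polynomial is zero. For $s=2$ the linear term $\pi_{\mu\nu\beta}\ell^\beta$ is also zero, because $\pi_{\mu\nu\beta}$ is symmetric in $\mu,\nu$ and antisymmetric in $\nu,\beta$. It remains to apply Lemma \ref{l:box} to $P_sv-\pi(\partial)\varphi$ and, if $\gamma=1$, to its first derivatives.
\end{proof}

We now compute the field scattered back by the mass.

\begin{lemma}\label{l:tail}
Let $C=p(\partial)E_\varphi$ be a pulse, with $p$ homogeneous of degree $s$. For $r\le t/2$ and $t$ large,
\[
-\Box^{-1}\overline{\chi_0Q_1C}=H+O(t^{-s-4}),
\]
where each derivative of the error gains a factor $t^{-1}$. The field $H$ is smooth and homogeneous of degree $-s-3$, and $\cR H(t,0)=t^{-2s-3}W(p)$. If $W(p)=0$, then $\cR\big(p(0,\partial_x)r^{-1}\big)=0$ for $r>0$.
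\end{lemma}

\begin{proof}
Let $H(z;w)=\frac1{4\pi}E*\overline{Q_1[p(\partial)E(\cdot-w)]}(z)$, for $r\le t/2$ and $|w|\ll t$. The backward cone of $z$ meets the forward cone of $w$ transversally, at distance $\approx t$ from the axis. So $H(z;w)$ is smooth, and it is homogeneous of degree $-s-3$ in $(z,w)$. Averaging against $\varphi(w)$ proves the first claim, with $H=H(\cdot\,;0)$.

For radial functions $a,b$, put
\[
I(a,b)(r)=\frac{r^2}{4\pi}\int_{\mathbb S^2}\big[\cR(1,-\partial_x)a\big]\ \overline{Q_1\,p(1,\partial_x)b}\ (rn)\,dn,
\]
where $\partial_t$ is replaced by 1 in $Q_1$. Then $I(e^{-r}/r,e^{-r}/r)=e^{-2r}\sum_{k=1}^{2s+3}c_kr^{-k}$. The Laplace transform of $E$ at 1 is $e^{-r}/r$, so homogeneity gives
\[
\cR H(t,0)=\sum_kc_k\int_0^\infty\frac{\delta^{(2s+3-k)}(t-2r)}{r^k}\,dr
=\frac{(2s+2)!}{t^{2s+3}}\sum_kc_k\frac{(-2)^{k-1}}{(k-1)!}.
\]
The last sum is the residue of $I(e^{-r}/r,e^{-r}/r)$ at $r=0$.

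We may replace the first argument by $e^r/r$. To see this, it suffices to show that $I(\frac{\sinh r}r,\frac{\cosh r}r)$ and $I(\frac{\sinh r}r,\frac{\sinh r}r)$ have no residue. In the first, $\cosh r/r$ and the function $1/r$ generating the coefficients of $Q_1$ are both odd in $r$. The integrand is therefore a sum of polynomials in $x$ times even functions of $r$, and $I$ is even. In the second, a residue could only come from a coefficient $\partial_i\partial_j(1/r)$ multiplied by a constant, and this has spherical mean zero.

Now $I(e^r/r,e^{-r}/r)$ is a polynomial in $1/r$ without constant term. Its residue is its leading coefficient at infinity, which involves only the principal symbols at $\ell=(1,-n)$. The principal symbol of the spin $s$ block of $\cP$ is
\[
v\mapsto B_g\big[g^{-1}(\ell,\ell)v-D(\ell)\Upsilon_g(\ell)v\big],
\]
where $B_g$ is algebraic, $B_mv=\bar v$, and $\Upsilon_m(\ell)v$ is the contraction of $\bar v$ with $\ell$. For $g=m$ and $v=p(\ell)$ the bracket vanishes. The variation of $g^{-1}(\ell,\ell)$ is $-4M/r$, and $\cR(\ell)D(\ell)=0$. So the residue is $-\frac{4M}{4\pi}\int\cR(\ell)p(\ell)\,dn$, which gives \eqref{W}.

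For the last claim, the operator $v\mapsto\la\bar p(\partial),v\ra$ is homogeneous of order $s$ and annihilates pure gauge fields. It is therefore a constant linear functional of $\cR v$. Applying this functional to $W(p)=0$ gives $\int\la\bar p(\ell),p(\ell)\ra\,dn=0$. For null $\ell$ the integrand is the squared norm of the transverse (and, if $s=2$, traceless) part of $p(\ell)$. Hence $p(\ell)$ is in the range of $D(\ell)$ on the null cone. So $\cR(\ell)p(\ell)$ is divisible by $m^{-1}(\ell,\ell)$, and the claim follows from $\Delta r^{-1}=0$.
\end{proof}

\section{Gauge corrections and zero resolvent bounds}

We use two cutoffs, each a function of $r/t$ times a cutoff to large $t$. The first, $\chi$, is supported in $r\le t/2$ and equals 1 for $r\le t/4$, $t\gg1$. The second, $\tc$, is supported in $r\le2t$ and equals 1 for $r\le3t/2$, $t\gg1$.

The three lemmas of this section form a cycle which gains $t^{-\sigma}$:
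\[
\bX^{b,1+\sigma}\ \longrightarrow\ X^{b+\sigma,\sigma}\times X^{b+1,\sigma}\ \longrightarrow\ \bX^{b+\sigma,\sigma}\ \longrightarrow\ \bX^{b+\sigma,1+\sigma}.
\]
In vacuum the second arrow is absent. Superscripts $h$ and $A$ denote components.

\begin{lemma}\label{l:G}
Let $b\le5$, $V=(h,A)\in\bX^{b,1+\sigma}$ and $(\cP V)^h\in X^{b+\sigma+2,-1}$. Then
\[
V\simeq-\tc\,\cD\Xi+C+V',\qquad V'\in X^{b+\sigma,\sigma}\times X^{b+1,\sigma}.
\]
Here $C$ is a pulse of spin 2, with degrees $d\ge2$ such that $b\le d+2<b+\sigma$, and $\Xi$ is a Poincar\'e field. If $b>0$, then $\Xi$ is a translation. If $b>1$ or $b\le-\sigma$, then $\Xi=0$.
\end{lemma}

\begin{proof}
We have $\fD V\subset X^{b+3,\sigma-2}\subset X^{b+\sigma+2,-1}$. By \eqref{Pstructure}, Lemma \ref{l:gauge} applies with $\gamma=1$:
\[
\chi_0h=D\zeta+C+k,\qquad\zeta\in X^{b-1,0},\quad k\in X^{b+\sigma,0},\quad\partial k\in X^{b+\sigma+1,0}.
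\]
We cannot use $\zeta$ itself as a gauge parameter, since it would displace the body. We first remove its Taylor polynomial on the axis.

By \eqref{korn}, $\partial^2\zeta\in X^{b+1,\sigma}$, so $\partial^2\zeta(t,0)=O_*(t^{-b-1-\sigma})$. Integrating twice along the axis, we find an affine vector field $\Xi$ with
\[
\partial(\zeta-\Xi)(t,0)=O_*(t^{-b-\sigma}),\qquad(\zeta-\Xi)(t,0)=O_*(t^{1-b-\sigma}).
\]
If $b\le-\sigma$ we take $\Xi=0$. Otherwise $D\zeta(t,0)=-k(t,0)\to0$, so $D\Xi=0$. Integrating $\partial^2\zeta$ inward from $r=t/2$ gives $\partial\zeta(t,0)=O_*(t^{-b})$, so $\Xi$ is constant if $b>0$. If $b>1$, then $\zeta(t,0)\to0$ and $\Xi=0$. In all cases $\tc\Xi\in X^{b-1,0}$.

Let $\zeta^\flat$ be $\chi$ times the first order Taylor polynomial in $x$ of $\zeta-\Xi$ at $x=0$. Put $\zeta'=\zeta-\tc\Xi-\zeta^\flat$. The bounds on the axis and Taylor's formula give
\[
\partial^j\zeta^\flat\in X^{b+\sigma-1+j,0},\qquad\zeta'\in X^{b-1,2+\sigma}.
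\]
Consider
\[
k'=\chi_0h-D(\tc\Xi+\zeta')-C=k+D\zeta^\flat.
\]
The first expression gives $k'(t,0)=O_*(t^{-b-1-\sigma})$. The second gives $k'\in X^{b+\sigma,0}$ and $\partial k'\in X^{b+\sigma+1,0}$. Integrating from the axis, we obtain $k'\in X^{b+\sigma,1}$.

Define $V'=V-\cD(\tc\Xi+\zeta')+\tc\,\cD\Xi-C$. Where $\chi_0=1$, its components are
\[
k'-\Lie_{\zeta'}(g-m)-2\,d\tc\odot\iota_\Xi(g-m),\qquad A-\iota_{\zeta'}F.
\]
All terms other than $k'$ lie in $X^{b+1,\sigma}$. For bounded $r$ and large $t$ we have $V'=V-\cD\zeta'=O_*(t^{-b-1-\sigma})$, which is better than needed.
\end{proof}

\begin{lemma}\label{l:E}
Let $b\le3$, $V\in X^{b+\sigma,\sigma}\times X^{b+1,\sigma}$ and $(\cP V)^A\in X^{b+\sigma+3,\sigma-3}$. Then $V\simeq C+V'$ with $V'\in\bX^{b+\sigma,\sigma}$. Here $C$ is a pulse of spin 1, with degrees $d\ge1$ such that $b\le d+1<b+\sigma$.
\end{lemma}

\begin{proof}
By \eqref{Pstructure}, $P_1(\chi_0A)\in X^{b+\sigma+3,\sigma-3}$. Lemma \ref{l:gauge} gives $\chi_0A=d\lambda+C+k$ with $k\in X^{b+\sigma+1,\sigma-1}$. Set $V'=V-\cD(0,\lambda)-C$. Where $\chi_0=1$ this is $(h,k)$. Since $\cD(0,1)=0$, the field $\cD(0,\lambda)$ depends only on $d\lambda$, which is $O_*(t^{-b-2\sigma})$ for bounded $r$.
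\end{proof}

The zero resolvent bound now restores the weight. This step is modelled on the interior estimate of \cite{MTT2}.

\begin{lemma}\label{l:N}
Let $V\in\bX^{b,\sigma}$, and suppose that $\cP V=0$ and $\cQ V=0$ for $r\le t/2$, $t\gg1$. Then $V\simeq V'$ with $V'\in\bX^{b,1+\sigma}$.
\end{lemma}

\begin{proof}
Regard $w(t)=(\chi V)(t,\cdot)$ as a family of time independent fields. Let $\cP_0,\cQ_0$ be the operators $\cP,\cQ$ with the time derivatives dropped. Each dropped term gains a factor $\la r\ra/t$, and $[\cP,\chi]$ is supported in $r\approx t$. Hence
\begin{equation}\label{frozen}
(\cP_0w,\cQ_0w)=(\chi\cP V,\cQ V)+O_*(t^{-b-1-\sigma})\quad\text{in }\bS^{\sigma-1}\times\fk^*.
\end{equation}
By \eqref{zero} and the hypothesis,
\begin{equation}\label{wN}
w=O_*(t^{-b-\sigma})\ \text{ in }\bS^\sigma,\qquad\cN w=O_*(t^{-b-1-\sigma})\ \text{ in }\bS^{1+\sigma}.
\end{equation}
The rest of the proof uses only \eqref{wN}.

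Write $\Lambda w(t)=(\eta(t),\kappa(t))$, with $\eta=(\xi,\lambda)$, $\kappa=(K,\lambda_K+c_1)$ and $K=c_0\partial_t+\mathbf c\times x$. Put $\varepsilon=t^{-b-\sigma}$. By the continuity of $\Lambda$, $\eta=O_*(\varepsilon)$ in $\bS^{2+\sigma}$ and $\kappa=O_*(\varepsilon)$. We improve these bounds in $r\le t$.

In that region, $\cD_0\eta+\cD_1\kappa=w-\cN w$ is $O_*(\varepsilon)$ in $\bS^\sigma$. In its first component the terms containing $g-m$ or $c_0$ are already of this size. Thus, at frozen time,
\[
D\xi+2(\mathbf c\times x)\cdot dx\,dt=O_*(\varepsilon)\quad\text{in }\cS^\sigma.
\]
The curl of the mixed components at $r\approx t$ gives $\mathbf c=O_*(t^{-b-1})$. So $D\xi=O_*(\varepsilon)$ in $\cS^\sigma$. Integrating \eqref{korn} outward from $r\approx R_0$ gives $\xi=O_*(\varepsilon)$ in $\cS^{1+\sigma}$. The second component now reads $d\lambda+c_1dt=O_*(\varepsilon)$ in $\cS^{\sigma-1}$. Hence $c_1=O_*(t^{-b-1})$, and altogether
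\[
\eta=O_*(t^{-b-\sigma})\quad\text{in }\bS^{1+\sigma},\qquad r\le t.
\]

Choose a primitive $\int\kappa$ which loses only one power of $t$ in each coefficient, and set $V'=V-\cD\big(\chi(\eta+\int\kappa)\big)$. For $r\approx t$ the two parts of this gauge parameter are $O_*(t^{1-b})$ and $O_*(t^{-b})$, which is acceptable. Where $\chi=1$,
\begin{equation}\label{inner}
V'=\cN w-\cD_1\partial_t\eta=O_*(t^{-b-1-\sigma})\quad\text{in }\bS^{1+\sigma}.
\end{equation}
This proves the lemma. Note that \eqref{inner} holds without the loss $t^\epsilon$ if \eqref{wN} does.
\end{proof}

\section{Charges and the motion of the body}

The field $\Xi$ in Lemma \ref{l:G} represents a permanent boost, displacement or rotation of the body. In the spirit of the laws of motion of Thorne and Hartle \cite{TH}, we exclude it by flux integrals at a large distance. The point of the next lemma is that very little decay of the remainder is needed.

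\begin{lemma}\label{l:motion}
Let $U=\tc\,\cD\Xi+V$, where $\Xi$ is a Poincar\'e field and all components of $V$ lie in $X^{c,\sigma}$. Suppose that $\cP U$ has compact support. If $c>0$, then $\Xi$ has no boost part. If $c>1$, then $\Xi$ is a symmetry.
\end{lemma}

\begin{proof}
The operator $BU=P_2(\chi_0U^h)-\chi_0(\cP U)^h$ lies in $\fD$. Since $U(t)$ has compact support, for large $t$ and every Poincar\'e field $\Theta$ we have
\[
\int(BU)^{0\mu}\Theta_\mu\,dx=0.
\]
Average this identity over $t\approx T$ with a smooth weight. Let $j=0$ if $\Theta$ is a translation, and $j=1$ otherwise. As $BV\in X^{c+3,\sigma-3}$ and $\sigma>0$, the contribution of $V$ is $O(T^{j-c+\epsilon})$.

Let $d=2$ if $\Xi$ has no boost part, and $d=1$ otherwise. By $(ii)$, for $r\approx t$,
\[
\cD\Xi=O(t^{-d}),\qquad\Lie_\Xi g=\Lie_\Xi\gl+O(t^{-d-1}),
\]
with corresponding bounds for derivatives. Thus $B(\tc\,\cD\Xi)$ contributes $O(T^{j-d})$ from the region $r\ge t$. In $r\le t$ it equals $P_2(\chi_0\Lie_\Xi g)$, because $\cP\cD=0$. The integral over this region is therefore
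\[
\mathfrak q_\Theta(\Lie_\Xi g;t)=\mathfrak q_\Theta(\Lie_\Xi\gl)+O(T^{j-d}).
\]
We conclude that $\mathfrak q_\Theta(\Lie_\Xi\gl)=O(T^{j-c+\epsilon}+T^{j-d})$. If $c>0$, this tends to zero for $j=0$, so $\Xi$ has no boost part by $(*)$. Then $d=2$, and if $c>1$ the same holds for $j=1$.
\end{proof}

\section{Proof of the main result}

\subsection{The iteration}
We first show that
\begin{equation}\label{stage}
U\simeq C+V,\qquad V\in\bX^{2s+1,1+\sigma},
\end{equation}
where $C=p(\partial)E_\varphi$ is a pulse of spin $s$ and $p$ is homogeneous of degree $s$.

At each stage we have $U\simeq\tc\,\cD\Xi+C+V$ with $V\in\bX^{b,1+\sigma}$, and we may lower $b$ at will. Modulo $C_c^\infty$,
\[
\cP V=-[\cP,\tc]\cD\Xi-\cP C.
\]
So $\cP V$ vanishes for $r\le t/2$, $t\gg1$, and so does $\cQ V$ by Section \ref{ss:charges}. The \emph{cycle at $b$} consists of Lemmas \ref{l:G}, \ref{l:E} and \ref{l:N}, and replaces $b$ by $b+\sigma$.

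\smallskip
1. By Proposition \ref{p:start} we may start with $\Xi=0$, $C=0$, and $b$ a negative multiple of $\sigma$. The cycles at $b\le-\sigma$ produce neither Poincar\'e fields nor pulses. We reach $b=0$.

\smallskip
2. At $b=0$, Lemma \ref{l:G} may produce a field $\Xi$. By Lemma \ref{l:motion} with $c=\sigma$, it has no boost part. Hence $\cP V\in X^{4,\infty}$. This suffices to finish the cycle, to run the cycle at $b=1-\sigma$, and to apply Lemma \ref{l:G} at $b=1$. These steps change $\Xi$ only by translations.

Now Lemma \ref{l:motion} applies with $c=1+\sigma$, and $\Xi$ is a symmetry. Therefore $\tc\,\cD\Xi\simeq(0,\lambda_\Xi\,d\tc)$ modulo $C_c^\infty$. Since $\lambda_\Xi\,d\tc\in X^{2,\infty}$, we absorb this term into $V$. We finish the cycle with $\Xi=0$ and reach $b=1+\sigma$.

\smallskip
3. The cycles at $1<b\le2s-\sigma$ produce no Poincar\'e fields and no pulses. We reach $b=2s$.

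\smallskip
4. The cycle at $b=2s$ produces a pulse $C$ of spin $s$ and degree $s$. Then $\cP C\in X^{s+5,\infty}$, which is what the cycle at $b=2s+1-\sigma$ requires. That cycle produces no further pulse, and \eqref{stage} follows.

\smallskip
If $s=1$, we apply Lemma \ref{l:G} once more, at $b=3$. This gives
\begin{equation}\label{stage1}
V\in X^{3+\sigma,\sigma}\times X^{4,\sigma}.
\end{equation}
In this case we use \eqref{stage1} in place of the bound in \eqref{stage}.

\subsection{The leading term}
Let $v\in X^{s+3,s-1+\sigma}$ be the spin $s$ component of $V$. By \eqref{Pstructure},
\[
P_s(\chi_0v)=-\chi_0Q_1C+X^{s+5+\sigma,\sigma-3}.
\]
Lemma \ref{l:gauge} with $c=c'=s+3$ gives $\chi_0v=D\zeta+k$, with $k\in X^{s+3,\sigma-1}$. By the last assertion of that lemma, together with Lemmas \ref{l:box} and \ref{l:tail},
\[
\chi(k-H)\in X^{s+3+\sigma,\sigma-1}.
\]
It follows that $P_sH$ decays faster than its homogeneity allows, so $P_sH=0$.

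We put $H$ in Fermi gauge along the axis. If $s=2$, let $\Gamma=\Gamma[H](t,0)$ and
\[
B_{\beta\mu}=-\int_t^\infty\Gamma_{\mu0\beta},\qquad
(\zeta_H)_\mu=-\int_t^\infty B_{0\mu}+B_{i\mu}x^i+\tfrac12\Gamma_{\mu ij}x^ix^j.
\]
If $s=1$, let $\zeta_H=-\int_t^\infty H_0(\cdot,0)+H_i(t,0)x^i$. In both cases $H^F=H-D\zeta_H$ is smooth and homogeneous, and it vanishes to order $s$ on the axis; for $s=2$ this follows from \eqref{korn}. Hence
\begin{equation}\label{fermi}
H^F=t^{-2s-3}\Psi^0(x)+O(t^{-2s-4}r^{s+1}),
\end{equation}
where $\Psi^0$ is a homogeneous polynomial of degree $s$ with $P_s\Psi^0=0$ and $\cR\Psi^0=W(p)$.

Set $\tilde H=k-\chi(k-H)-D(\chi\zeta_H)$. It equals $H^F$ where $\chi=1$. Therefore
\[
\tilde H\in X^{s+3,s},\qquad P_s\tilde H+\chi_0Q_1C\in X^{s+5+\sigma,\infty}.
\]
The field $V-\chi_0\tilde H$ satisfies the same bounds as $V$, and the spin $s$ component of $\cP(V-\chi_0\tilde H)$ lies in $X^{s+5+\sigma,s-3}$. We apply to this field Lemma \ref{l:G} at $b=5$ if $s=2$, and Lemma \ref{l:E} at $b=3$ if $s=1$. The result is
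\[
U\simeq C+C'+\chi_0\tilde H+V_2,\qquad V_2\in\bX^{2s+1+\sigma,\sigma},
\]
with a pulse $C'$ of degree $s+1$.

Let $w=\chi V_2$ and $\delta_0=2\sigma-1<\sigma$. The error in \eqref{frozen} is $O_*(t^{-2s-3-\delta_0})$. Where $\chi=1$ and $t$ is large, \eqref{fermi} and $P_sH^F=0$ give
\[
(\cP,\cQ)V_2=-(\cP,\cQ)(\chi_0H^F)=-t^{-2s-3}(\cP,\cQ)(\chi_0\Psi^0)+O(t^{-2s-4}\la r\ra^{s-2}).
\]
The last term is $O(t^{-2s-3-\sigma})$ in $\bS^{\sigma-1}$. Since $\cP(\chi_0\Psi^0)\in\cS^{s-3}$, the same is true of the main term in the region $r\gtrsim t$. In that region $\chi\cP V_2$ is of the size of the error in \eqref{frozen}. Altogether,
\[
t^{2s+3}(\cP_0w,\cQ_0w)=-(\cP,\cQ)(\chi_0\Psi^0)+O_*(t^{-\delta_0}).
\]
By \eqref{zero}, the map $(\cP,\cQ)U\mapsto\cN U$ extends continuously to the closure of its domain. So there is $\Psi^1\in\bS^{1+\sigma}$ with
\begin{equation}\label{limit}
\cN w=t^{-2s-3}\Psi^1+O_*(t^{-2s-3-\delta_0}).
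\end{equation}
Since $(\cP,\cQ)\cN=(\cP,\cQ)$, the field $\Psi=\chi_0\Psi^0+\Psi^1$ satisfies $\cP\Psi=0$ and $\cQ\Psi=0$. The field strength of its spin $s$ component is $W(p)+O(r^{\sigma-1})$.

Now \eqref{wN} holds without loss for $b=2s+2-\sigma<2s+1+\sigma$. The proof of Lemma \ref{l:N} gives $V_2\simeq V'\in\bX^{b,1+\sigma}$, and we set
\[
\tilde U=C+C'+\chi_0\tilde H+V'.
\]
For $r\le t/4$ and large $t$ we have $\tilde U=\chi_0H^F+\cN w-\cD_1\partial_t\eta$. Thus (a) follows from \eqref{fermi} and \eqref{inner}. Since $w=O_*(t^{-2s-1-2\sigma})$ and $\Lambda$ is continuous, $\partial_t\eta=O_*(t^{-2s-3-\delta_0})$ on compact sets. With \eqref{limit} this proves (b). Finally, $\tilde U-C\in X^{c,0}$ for some $c>s+2$, which proves (c).

\subsection{Sharpness}
The covariant form of \eqref{korn} recovers $\eta$ along curves from $\cD\eta$ and finitely many constants. So $\cD$ has closed range in $C^\infty$ of the exterior. If some $U'\simeq U$ were $o(t^{-2s-3})$, then $\Psi=\cD\eta$ there. Integration along rays gives $\xi=O(r^3)$ if $s=2$, and $\xi=O(r^{2+\sigma})$ if $s=1$, with corresponding bounds for derivatives. The field strength of the spin $s$ component of $\cD\eta$ then tends to zero, so $W(p)=0$.

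Now assume $(v)$. Let $p_0$ be any admissible homogeneous polynomial of degree $s$, and put $Y_0=p_0(0,\partial_x)r^{-1}$. We construct a localized perturbation for which
\begin{equation}\label{goal}
\cR\big(p(0,\partial_x)r^{-1}\big)=\cR Y_0.
\end{equation}
This will finish the proof. Indeed, the fields $\cR Y_0$ include the ten static mass and current quadrupoles if $s=2$, and the six static dipoles if $s=1$. By Lemma \ref{l:tail}, the left side of \eqref{goal} is a linear function of $W(p)$. So the values $W(p)$ fill a space of dimension 10, respectively 6.

We use the following consequence of \cite[Theorem 1.2]{IMOT}, which applies because the symbol of $\cD$ is injective at nonzero complex covectors. On a ball, a test field orthogonal to $\ker\cD$ equals $\cD^*$ of a smooth field supported in the closed ball, with a gain of one Sobolev derivative. The same holds for the flat stationary operators. On any open set it follows that
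\begin{equation}\label{bog}
\cD^*C_c^\infty=C_c^\infty\cap(\ker\cD)^\perp,
\end{equation}
since a linear functional vanishing on $\cD^*C_c^\infty$ is given on each ball, and hence globally, by an element of $\ker\cD$.

\smallskip
1. \emph{A stationary solution near infinity.} We find $Y$ on $r\ge R$, with $R$ large, such that $\cP Y=0$ and all components of $Y-Y_0$ lie in $\cS^{-s-3/2}$. We work in scale invariant weighted Sobolev spaces of a fixed high order, with fields of size $r^{-s-3/2}$ and sources of size $r^{-s-7/2}$.

The flat divergence has the bounded right inverse $B=\overline{D\Delta^{-1}}$. The flat field operator has a bounded right inverse $G$ on divergence free sources. To construct it, note that the fluxes of such a source against time independent flat Killing parameters vanish, by decay. The source therefore has a divergence free extension to $\R^3$. We apply $\Delta^{-1}$ and the bar, and discard the finitely many multipoles which decay too slowly. By homogeneity, each of these solves the flat homogeneous equation.

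If $\cD^*f=0$, then $\dv f$ is smaller than its natural size by a factor $O(R^{-1})$. So $f-\cP G(f-B\dv f)$ has norm $O(R^{-1})\|f\|$, and it is again annihilated by $\cD^*$. Iterating, we solve $\cP(Y-Y_0)=-\cP Y_0\in\cS^{-s-4}$. Passing to the wave map and Lorenz gauge makes $Y$ a symbol, by elliptic regularity.

\smallskip
2. \emph{The source.} Let $\psi$ be a cutoff equal to 1 near infinity and supported in $r>R$, where we may assume $\chi_0=1$. Put $f_0=\cP(\psi Y)$. Every $\kappa\in\ker\cD$ on $\{r>R\}$ has $\xi=O(r)$ and $\lambda=O(\log r)$ on bounded time intervals. By Section \ref{ss:charges}, $q_\kappa(f_0)$ does not depend on $\psi$. Moving the cutoff to infinity shows that $q_\kappa(f_0)=0$.

Take $\phi\in C_c^\infty(\R)$ with integral 1. We have $\cD^*(\phi f_0)=-\phi'\cD_1^*f_0$. By \eqref{bog}, $-\phi\,\cD_1^*f_0=\cD^*f_1$ for some $f_1\in C_c^\infty(\{r>R\})$. Then $f=\phi f_0-\partial_tf_1$ satisfies $\cD^*f=0$ and $\int f\,dt=f_0$. Let $U$ be the localized perturbation with $\cP U=f$ given by $(v)$. Since $q_\kappa(f)=0$, we have $\cQ U=0$ at all times.

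\smallskip
3. \emph{The time integral.} Let $C+V\simeq U$ be as in \eqref{stage} and \eqref{stage1}, so that $V\in X^{s+2+\sigma,0}$. Then $\int V\,dt\in\cS^{-s-3/2}$. For the part $t\ge2r$ of the integral this follows from \eqref{Xa}. For the part $t\approx r$ it follows by interpolating \eqref{Xb} with the polynomial bounds for $S^j\Omega^\alpha V$. Consequently
\[
Y'=\int(C+V)\,dt-\psi Y=(p-p_0)(0,\partial_x)r^{-1}+\cS^{-s-3/2}.
\]
Also $\cP Y'=0$ and $\cQ Y'=0$. By \eqref{zero}, $Y'=\cD(\eta+t\kappa)$. The vector field $\xi+tK$ of this parameter satisfies $\xi\in\cS^{2+\sigma}$ and $\Lie_{\xi+tK}g\in\cS^{-5/2}$.

We move the terms containing $g-m$ to the right and use \eqref{korn}, as in Lemma \ref{l:N}, three times. The first step removes the rotation part of $K$ and gives $\xi\in\cS^{1+\sigma}$. The second gives $K=0$ and $\xi\in\Xi+\cS^\sigma$, with $\Xi$ a time independent Poincar\'e field. The third gives $\xi=\Xi+\xi'$ with $\xi'\in\cS^{\sigma-1}$, after adjusting $\Xi$. Hence
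\[
\Lie_\Xi\gl+D\xi'\in\cS^{\sigma-3}.
\]
Evaluating the flat charges at infinity and using $(*)$, we see that $\Xi$ is a symmetry. Then $D\xi'\in\cS^{\sigma-3}$, and so $\xi'\in\cS^{\sigma-2}$. The field strength of the spin $s$ component of $Y'$ is $\cR\Lie_{\xi'}(g-m)\in\cS^{\sigma-6}$ if $s=2$, and $d\,\iota_{\xi'}F\in\cS^{\sigma-5}$ if $s=1$. In both cases it is $o(r^{-2s-1})$. As both sides of \eqref{goal} are homogeneous of degree $-2s-1$, they are equal. This completes the proof of Theorem \ref{main}. \qed

\end{document}
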